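# Finite $N$ corrections in $\beta$-ensembles as a random conformal change of variable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $n$ smallest eigenvalues of a Laguerre–Wishart matrix, of any size $N\ge n+2$ and any Dyson index $\beta>0$, have exactly the law of $f(X_1),\dots,f(X_n)$. Here $X$ is an $n$-point Jacobi ensemble and $f$ is a random conformal map independent of $X$. The hard edge and Tracy–Widom limits have exact representations of the same kind, so that all finite $N$ corrections are carried by the law of $f$. The representation extends to analytic potentials, at a hard edge, in the bulk and at a regular soft edge, with total variation errors smaller than any power of $N$. We deduce that the first correction at a hard edge is a rescaling, for every $\beta$ and a wide class of potentials. We also obtain bulk universality of spacing ratios at rate $\log N/N$, with no regularity assumption on the global spectrum.

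## 1. Introduction

Consider $N$ eigenvalues $\lambda_1<\dots<\lambda_N$ in an interval $\mathcal I$, with joint density

$$
\frac1{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^N w(\lambda_i),\qquad \beta>0. \tag{1}
$$

Wishart matrices built from $M\times N$ real or complex Gaussian matrices correspond to $\beta=1$ or $2$, with $w(\lambda)=\lambda^ae^{-\lambda}$ and $a=\beta(M-N+1)/2-1$. Let $F_N(t)=\mathbb P(\lambda_1\ge t)$. For fixed $a$, the function $F_N(x/N)$ converges to the hard edge law $F_\infty(x)$. For $\beta=2$, Edelman, Guionnet and Péché [2] conjectured that

$$
F_N\Big(\frac xN\Big)=F_\infty\Big(x\Big(1+\frac a{2N}\Big)\Big)+o\Big(\frac1N\Big). \tag{2}
$$

This was established by Perret and Schehr [1], and independently by Bornemann and by Hachem, Hardy and Najim [3]. Perret and Schehr pointed out that in most known cases the first correction only modifies the scaling variable. They also found indications that at the soft edge it is neither a shift nor a rescaling.

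Much has been learned since; see [7] for a survey of the hard edge. Forrester and Trinh [4] extended (2) to all $\beta$ when $a$ is an integer. At the soft edge with $\beta=2$, Bornemann [5] found that the first correction combines $s^2F'(s)$ and $F''(s)$, where $F$ is the Tracy–Widom law. He observed that the next corrections are also linear in the derivatives of $F$. Liu, Mao and Zhang [6] obtained full expansions at both edges for $\beta=2$ and regular one-cut polynomial potentials. For general $\beta$, the edge limits were constructed in [8, 9], and universality of local statistics was proved in [10–14].

Why should finite $N$ corrections look like a change of variable? We show that they are one, provided the change of variable is allowed to be nonlinear and random. This is an identity in law at finite $N$. The random map is conformal, so Koebe's theorem controls its distortion with constants that depend neither on $N$ nor on the potential.

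Several ingredients come from earlier work. Conditioning on the eigenvalues outside a block is the starting point of [10]. Asymptotic comparisons of $\beta$-ensembles by changes of variables were introduced in [12, 13]. Our maps are generated by $\mathrm{SLE}_{2\beta}(\rho)$, and we use the martingale of Schramm and Wilson [15]. In that martingale the eigenvalues are screening charges of conformal dimension one, as in the Dotsenko–Fateev integrals used by Dubédat [16]. The resulting Markov property resembles that of the couplings of SLE with the free field [17]. To our knowledge, its use to transport $\beta$-ensembles is new.

## 2. Summary of main results and outline of the paper

Throughout, $a>-1$ and $n\ge\max(2,\beta,1/\beta)$. Let $J_n(a)$ be the Jacobi ensemble $0<X_1<\dots<X_n<1$ with density proportional to

$$
\prod_{i<j}|X_i-X_j|^\beta\prod_{i=1}^n X_i^a(1-X_i)^{\beta-1}.
$$

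Let $\mathcal S$ be the class of univalent (holomorphic and injective) functions on $\mathbb C\setminus((-\infty,0]\cup[1,\infty))$ that are real and increasing on $(0,1)$. Let $\mathcal S_0\subset\mathcal S$ consist of those that are univalent on $\mathbb C\setminus[1,\infty)$ and vanish at $0$.

A random vector is an *$\mathcal S$-image of $J_n(a)$* if it has the law of $(f(X_1),\dots,f(X_n))$, where $f\in\mathcal S$ is random and **independent of $X$**. It is an image *up to $\delta$* if its law is within total variation distance $\delta$ of such a law. We use the same terms for $\mathcal S_0$.

Call $V$ *electrostatic* if, on every compact subinterval of $\mathcal I$, it is a uniform limit of finite sums

$$
c-\sum_j\gamma_j\log|\lambda-z_j|,\qquad \gamma_j>0,
$$

with real $z_j$ outside that subinterval. Call it *one-sided* if the $z_j$ can be taken on the right. The potentials $\lambda$ and $-\gamma\log(1-\lambda)$, $\gamma\geq 0$, are one-sided. The potential $\lambda^2$ is electrostatic on $\mathbb R$, and so is $\lambda^p$ on $(0,\infty)$ for $1\le p\le2$.

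**Theorem 1 (exact representation).** *Let $w=\lambda^ae^{-V}$ on $[0,A)$, where $A\le\infty$.*

*(i) If $V$ is one-sided and $n\le N-2$, then $(\lambda_1,\dots,\lambda_n)$ is an $\mathcal S_0$-image of $J_n(a)$.*

*(ii) If $V$ is electrostatic and $2\le k\le N-n-2$, then $(\lambda_{k+1},\dots,\lambda_{k+n})$ is an $\mathcal S$-image of $J_n(\beta-1)$. This also holds for $w=e^{-V}$ on any interval.*

For Wishart matrices, part (i) covers both regimes of [1], namely $a$ fixed and $a$ of order $N$.

**Corollary 2 (the limit laws).** *The first $n$ points of the hard edge process are an $\mathcal S_0$-image of $J_n(a)$. The top $n$ points of the $\mathrm{Airy}_\beta$ process have the law of $f(Y_1),\dots,f(Y_n)$. Here $Y$ is the $n$-point ensemble with weight $y^{\beta-1}e^{-y}$, and $f$ is an independent random univalent function on $\mathbb C\setminus(-\infty,0]$, increasing on $(0,\infty)$.*

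Thus a Tracy–Widom variable is exactly a random conformal image of the largest eigenvalue of an $(n+1)\times n$ Wishart model.

The next theorem needs only local analyticity. We normalize the disc of analyticity to be the unit disc.

**Theorem 3 (analytic potentials).** *Let $V$ extend holomorphically to the unit disc, with $|V|\le L$ there. There are $c,C>0$, depending only on $\beta$ and $a$, such that the following holds for $0<h\le c$ and integers $K\ge1$ for which the indices below lie in $[1,N]$. Put*

$$
\delta=n(L+K)e^{-cK/n}.
$$

*(i) Hard edge. Let $w=\lambda^ae^{-V}$ on an interval with left end $0$, and let $Lh\le cK$. Then $(\lambda_1,\dots,\lambda_n)$ is an $\mathcal S_0$-image of $J_n(a)$ up to*

$$
C\delta+\mathbb P(\lambda_{n+K+1}>h).
$$

*(ii) Bulk. Let $w=e^{-V}$ and $Lh^2\le cK$. Then $(\lambda_{k+1},\dots,\lambda_{k+n})$ is an $\mathcal S$-image of $J_n(\beta-1)$ up to*

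$$
C\delta+\mathbb P(\lambda_{k-K}<-h\ \text{ or }\ \lambda_{k+n+K+1}>h).
$$

*(iii) Soft edge. Let $w=e^{-V}$, $\mathcal I\supset(-1,1)$ and $Lh^2\le cK$. Let $0<\ell\le h/8$, and let $m\ge1$ be an integer with $C^mn\le K$. Then $(\lambda_1,\dots,\lambda_n)$ is an $\mathcal S$-image of $J_n(n)$ up to*

$$
C\Big[\delta+e^{-cn}+n^2(\ell/h)^m+\mathbb P(\lambda_1<-\ell\ \text{ or }\ \lambda_{n+1}>\ell\ \text{ or }\ \lambda_{n+K+1}>h)\Big].
$$

To read these bounds, take $V=NV_0$ with $V_0$ continuous, confining, and analytic near the point considered. The empirical measure concentrates around the equilibrium measure $\mu$ at speed $N^2$ [18, §2.6], and the integrable factor $\lambda^a$ does not affect this. Take $h$ small and fixed, and $K$ proportional to $N$.

At a hard edge $\mu([0,h])\asymp h^{1/2}\gg h$. At a point of positive density, the mass on each side is of order $h\gg h^2$. In both cases the error is $O(N^2e^{-cN/n})$ for $n\le cN$.

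At a regular one-cut soft edge the mass is of order $h^{3/2}\gg h^2$. Take $n=\lfloor N^{1-\epsilon}\rfloor$ and $\ell=N^{-\epsilon/2}$. The rigidity estimate of [11] then makes the error smaller than any power of $N$.

The first application extends (2). Here $F_\infty(x)=\lim F_N(x/N)$ for the Wishart weight with the same $\beta$ and $a$.

**Theorem 4 (first correction at a hard edge).** *Let $w=\lambda^ae^{-NV_0}$ on a compact interval $[0,A]$, with $a>\max(-1,-\beta)$. Suppose that $V_0$ is $C^2$ and analytic near $0$, and that the density of $\mu$ is asymptotic to $\rho_0\lambda^{-1/2}$ at $0$, with $\rho_0>0$. Put*

$$
T=\sum_{i=1}^N\Big(1-\frac{\lambda_i}A\Big)V_0'(\lambda_i),\qquad
c_N=N\,\mathbb ET+\frac{N(a+1)+\frac\beta2N(N-1)}A+\frac{aN}\beta V_0'(0).
$$

*Then $c_N\sim\frac\beta2\pi^2\rho_0^2N^2$ and, locally uniformly in $x>0$,*

$$
F_N\Big(\frac x{c_N}\Big)=F_\infty(x)+O\Big(\frac{\log^2N+\operatorname{Var}T}{N^2}\Big). \tag{3}
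$$

So the $1/N$ correction is a pure rescaling whenever $\operatorname{Var}T=o(N)$. The variance is bounded if $a\ge-1/2$ and $V_0(s^2)$ is uniformly convex, by the Brascamp–Lieb inequality in the variables $\sqrt{\lambda_i}$. It is also bounded for $a=0$ and off-critical one-cut analytic potentials [19]. For the Wishart weight the proof gives $c_N=N+a/\beta$ with error $O(N^{-2})$, which contains (2).

The second application concerns ratios of spacings. Fix $r\ge1$ and let

$$
R_k=\Big(\log\frac{\lambda_{k+j+1}-\lambda_{k+j}}{\lambda_{k+1}-\lambda_k}\Big)_{1\le j\le r}.
$$

**Theorem 5 (rate of bulk universality).** *There is a law $\pi_{\beta,r}$ on $\mathbb R^r$ such that, for every $1$-Lipschitz $\Phi$ with $|\Phi|\le1$ and every ensemble in Theorem 1(ii),*

$$
\Big|\mathbb E\Phi(R_k)-\int\Phi\,d\pi_{\beta,r}\Big|\le\frac{C(\beta,r)}{\min(k,N-k)}.
$$

*Now let $w=e^{-NV_0}$, with $V_0$ continuous, confining and analytic near $x_0$. Suppose that the density of $\mu$ is bounded below by a positive constant near $x_0$, and that $k/N\to\mu((-\infty,x_0])$. Then the same difference is $O(\log N/N)$.*

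The first constant does not depend on the potential. The second statement allows any number of cuts, and singular points elsewhere in the spectrum.

Section 3 introduces the Loewner flows and their Markov property. Section 4 proves Theorem 1 and Corollary 2. Section 5 proves Theorem 3(i), (ii) and Theorem 5. Section 6 proves Theorem 4, and Section 7 treats the soft edge. Two appendices collect elementary estimates.

## 3. Loewner flows driven by the eigenvalues

### 3.1. Charges and their evolution

A *configuration* consists of an interval $I=(b_-,b_+)$ and finitely many distinct points $p\notin I$ carrying real charges $\gamma_p$. Its *ensemble* is (1) on $I$, with $n$ particles $y_1<\dots<y_n$ and weight $\prod_p|y-p|^{\gamma_p}$. Each particle is given charge $\beta$.

Non-real points are called *far*. They come in conjugate pairs with equal charges, of either sign. The real points are arranged as follows.

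- On the right, $b_+$ has charge $\beta-1$. The next point, $W_+$, has charge $1$. The one after it has charge $\beta$, and all further charges are positive.
- On the left there are two possibilities. In the *wall case*, $b_-$ has charge $a$ and no real point lies beyond it. Otherwise $b_-$ has charge at least $\beta-1$, and the next point, $W_-$, has charge $1$. If more points follow, the first has charge $\beta$, and the rest are positive with at most one exception, which exceeds $-1$.

We call $W_\pm$ the *drivers* and make one or both of them *active*. Sums over $W$ run over the active drivers. Given the particles, consider

$$
\partial_sg_s(z)=\sum_W\frac2{g_s(z)-W},\qquad g_0(z)=z, \tag{4}
$$

$$
dW=\sqrt{2\beta}\,dB_W+\sum_{W'\ne W}\frac{2\,ds}{W-W'}+\sum_{p\ne W}\frac{2\gamma_p\,ds}{W-p}. \tag{5}
$$

The $B_W$ are independent Brownian motions. The last sum includes the particles and the other driver. Every point other than an active driver moves with $g_s$, and two such points satisfy

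$$
d\log(p-q)=-\sum_W\frac{2\,ds}{(p-W)(q-W)}. \tag{6}
$$

In particular, real points not separated by an active driver approach each other, and $I_s=g_s(I)$ shrinks.

The inverse $g_s^{-1}$ maps the upper half plane conformally into itself [20, Ch. 4]. Before any collision, Schwarz reflection therefore shows that

$$
f_s(x)=g_s^{-1}\big(b_-(s)+x|I_s|\big) \tag{7}
$$

belongs to $\mathcal S$. In the wall case we can reflect across all of $(-\infty,b_+(s))$, so $f_s\in\mathcal S_0$ if $b_-=0$.

**Lemma 6.** *Fix $\eta>0$. Stop at time $1/\eta$, or when a far point comes within $\eta$ of an active driver, or, if both drivers are active, when $|I_s|=\eta$. Almost surely no active driver meets another point up to this time.*

*Proof.* Let $u$ be the distance from an active driver to an adjacent real point $q$. The charge and the motion of $q$ contribute $(2+2\gamma_q)/u$ to the drift of $u$.

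If $q=b_\pm$, this is at least $2\beta/u$. The charges behind $q$, listed by increasing distance, have nonnegative partial sums because $n\beta\ge1$. By Abel summation their total contribution is nonnegative.

If $q$ is the outer neighbour, then $\gamma_q=\beta$, and the charges behind it contribute at least $-2/u$. The total is again at least $2\beta/u$.

The remaining terms are bounded when $u$ is small. Indeed, a driver increases the distance between its own two neighbours, and the other driver can decrease that distance only at a bounded exponential rate. So near zero, $u/\sqrt{2\beta}$ dominates a three-dimensional Bessel process with an added bounded drift. Such a process does not hit zero. ∎

### 3.2. The Markov property

Sample the particles from the ensemble of the configuration, and then run (4)–(5).

**Lemma 7.** *Let $\tau$ be a stopping time determined by the drivers' paths and the initial configuration, without reference to the particles. Suppose that for every position of the particles, $\tau$ is almost surely finite and precedes any collision. Then, conditionally on the paths up to $\tau$, the points $g_\tau(y_1),\dots,g_\tau(y_n)$ form the ensemble of the configuration at time $\tau$.*

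*Proof.* Let $P$ be the law of the drivers when the last sum in (5) is omitted. Put $\Delta(\gamma)=\gamma(\gamma+2-\beta)/(2\beta)$ and, following [15], define

$$
\mathcal M_s=\prod_{\{p,q\}}|p-q|^{\gamma_p\gamma_q/\beta}\;
\exp\Big(-\sum_p\Delta(\gamma_p)\int_0^s\sum_{W\ne p}\frac{2\,ds'}{(p-W)^2}\Big).
$$

Here $p$ and $q$ range over all points, including particles and drivers.

Fix an active driver $W$ and write $v_p=1/(p-W)$. By Itô's formula and (6), its contribution to the drift of $d\mathcal M/\mathcal M$ under $P$ is

$$
\frac{2-\beta}\beta\sum_p\gamma_pv_p^2-\frac2\beta\sum_{\{p,q\}}\gamma_p\gamma_qv_pv_q-2\sum_p\Delta(\gamma_p)v_p^2+\frac1\beta\Big(\sum_p\gamma_pv_p\Big)^2=0,
$$

where the sums exclude $W$. So $\mathcal M$ is a positive local martingale up to the first collision, and weighting by it produces the last sum in (5).

By Girsanov's theorem and localization, the law of the paths given $y$ has density $\mathcal M_\tau/\mathcal M_0$ with respect to $P$, on the event that $\tau$ precedes the first collision. This event does not depend on $y$, because the particles lie between $b_-$ and $b_+$.

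The initial density of $y$ is proportional to $\mathcal M_0$. Hence the joint law of particles and paths is proportional to $\mathcal M_\tau\,dy\,dP$. Since $\Delta(\beta)=1$, the factors of $\mathcal M_\tau$ that depend on $y$ are

$$
\prod_{i<j}|g_\tau(y_i)-g_\tau(y_j)|^\beta\;\prod_{i,p}|g_\tau(y_i)-p(\tau)|^{\gamma_p}\;\prod_ig_\tau'(y_i),
$$

with $p$ now running over the configuration. The last product is the Jacobian of the change of variables. ∎

We record a variant for the wall case. For $b_-\le t<b_+$, move the wall to $t$ and put

$$
Z(t)=\prod_{p\ne b_-}|t-p|^{a\gamma_p/\beta}
\int_{t<y_1<\dots<y_n<b_+}\prod_{i<j}|y_i-y_j|^\beta\prod_i\Big[(y_i-t)^a\prod_{p\ne b_-}|y_i-p|^{\gamma_p}\Big]dy.
$$

Let $Q_t$ be the corresponding law of the driver's path, and let $Z_\tau$ be the same function for the configuration at time $\tau$.

Integrating $\mathcal M_\tau$ over $y$ shows that $Z(t)\,dQ_t$ equals $g_\tau'(t)^{\Delta(a)}Z_\tau(g_\tau(t))\,dP$ times a positive factor independent of $t$. Suppose that $\tau$ satisfies the hypothesis of Lemma 7 for both positions of the wall. Then, for any event $E$ determined by the path up to $\tau$,

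$$
\frac{Z(t)}{Z(b_-)}\,Q_t(E)=\mathbb E_{Q_{b_-}}\Big[\mathbf 1_E\Big(\frac{g_\tau'(t)}{g_\tau'(b_-)}\Big)^{\Delta(a)}\frac{Z_\tau(g_\tau(t))}{Z_\tau(g_\tau(b_-))}\Big]. \tag{8}
$$

## 4. Exact representation for finite $N$

The flow pushes away every charge except the two endpoints.

**Lemma 8.** *Consider a configuration without far points, and let $\eta>0$. After at most two runs to which Lemma 7 applies, the function $\sum_{p\ne b_\pm}\gamma_p\log|y-p|$ oscillates by at most $\eta$ on the final interval.*

*Proof.* Activate $W_+$ alone until $u=W_+-b_+$ reaches a large value $R$. If $z$ is the next point on the right, then $\partial_s(z-b_+)\ge8/(z-b_+)$, so $z-b_+\ge4\sqrt s$.

After time $R^2$, and while $u\le R$, all points on the right are therefore at distance at least $R$ from $W_+$. By the proof of Lemma 6, the points on the left contribute nonnegatively to the drift of $u$. This drift is thus bounded below, and $u$ reaches $R$ almost surely.

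If there is a left driver, next activate it alone until $b_--W_-=R$. This takes a finite time for the same reason. By (6), the ratio $(W_+-b_+)/|I_s|$ increases during this run.

At the end, every point other than $b_\pm$ is at distance at least $R|I_\tau|/|I_0|$ from $I_\tau$. The oscillation is then at most $|I_0|R^{-1}\sum_p|\gamma_p|$. ∎

Let $f$ be the map (7) for the combined flow. By Lemma 7, the conditional density of $(f^{-1}(y_i))_i$ given the paths is within a factor $e^{\pm n\eta}$ of the density of $J_n(\gamma_{b_-})$. The map $f$ is a function of the paths. So the original ensemble is an image of $J_n(\gamma_{b_-})$ up to an arbitrarily small error.

*Proof of Theorem 1.* For (i), condition on $\lambda_{n+1},\dots,\lambda_N$, and put $b_-=0$ and $b_+=\lambda_{n+1}$. The first $n$ eigenvalues then have weight

$$
y^a(b_+-y)^\beta e^{-V(y)}\prod_{j\ge n+2}(\lambda_j-y)^\beta.
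$$

Approximate $V$ uniformly on $[0,\lambda_{n+2}]$ by positive charges on the right. Create a driver at $b_++\varepsilon$ by the replacement

$$
(b_+-y)^\beta\ \longrightarrow\ (b_+-y)^{\beta-1}(b_++\varepsilon-y). \tag{9}
$$

Both steps change the conditional law arbitrarily little in total variation. They produce a configuration in the wall case, so Lemma 8 applies.

All choices can be made measurably in the conditioned eigenvalues, and the target law $J_n(a)$ does not depend on those eigenvalues. Averaging shows that $(\lambda_1,\dots,\lambda_n)$ is an $\mathcal S_0$-image of $J_n(a)$ up to any positive error. Lemma A of Appendix A removes the error.

For (ii), condition on all eigenvalues outside the block. Approximate $V$ on $[\lambda_{k-1},\lambda_{k+n+2}]$, and apply (9) at both $b_-=\lambda_k$ and $b_+=\lambda_{k+n+1}$. The factor $\lambda^a$, if present, is the one charge allowed to be negative. The rest is unchanged. ∎

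*Proof of Corollary 2.* The first assertion follows from Theorem 1(i), Lemma A, and the joint convergence of the rescaled smallest Wishart eigenvalues [8].

For the second, fix $N\ge n+2$ and let $a\to\infty$ in the Wishart ensemble. From the densities, the points $(a-\lambda_i)/\sqrt a$ converge to the Gaussian ensemble, and the points $a(1-X_i)$ converge to the ensemble $Y$. The maps

$$
y\longmapsto \frac{a-f(1-y/a)}{\sqrt a}
$$

are univalent on $\mathbb C\setminus(-\infty,0]$ and increasing on $(0,\infty)$. Lemma A gives the representation for the top $n$ Gaussian eigenvalues. After an affine rescaling, these converge as $N\to\infty$ to the top $n$ points of $\mathrm{Airy}_\beta$ [9]. Apply Lemma A once more. ∎

## 5. Analytic potentials at the hard edge and in the bulk

A general potential has complex singularities, so the flow can be run only for a short time. We show that the neighbouring eigenvalues force $I_s$ to shrink exponentially during that time. The potential is then almost constant on $I_s$.

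### 5.1. Far charges

Write $V(z)=\sum v_jz^j$, so that $|v_j|\le L$. For real $|y|<1/2$,

$$
V(0)-V(y)=\frac1\pi\int_0^{2\pi}\log\big|y-\tfrac12e^{i\theta}\big|\sum_{j\ge1}j2^{-j}v_j\cos(j\theta)\,d\theta.
$$

Riemann sums give far points on the circle of radius $1/2$, with total absolute charge at most $CL$. Up to a constant, they reproduce $V$ arbitrarily well in $C^2([-1/4,1/4])$.

Suppose that the active drivers stay in $[-H,H]$ for a time at most $H^2$. Then (4) gives

$$
|g_s(z)-z|\le16H^2/|z|\le|z|/4\qquad\text{for }|z|\ge8H. \tag{10}
$$

So the far points stay away from the drivers when $H\le1/16$.

### 5.2. The contraction estimate

Condition on the eigenvalues outside the block, and create drivers by (9). At a hard edge, activate $W_+$ and put $\omega=W_+-g_s(0)$. Otherwise activate both drivers and put $\omega=W_+-W_-$. Choose $\varepsilon$ so that $\omega_0\le2|I_0|$.

Call the particles, $b_\pm$ and the drivers *inner*, and all other points *outer*. Let $\Lambda_s=\log(|I_0|/|I_s|)$. Let $O_s$ be the integrated contribution of the outer points to the drift of $\log\omega$.

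**Lemma 9.** *Suppose that the inner points have total absolute charge at most $Cn$. For every $c_0>0$ there are $c_1,c_2>0$ with the following property. With probability at least $1-C'e^{-c_2K}$, the process $O_s$ does not reach $-c_0K$ before $\Lambda_s$ reaches $\Lambda_*=c_1K/n$.*

*Proof.* Let $u_W$ be the distance from $W$ to $I_s$. By (6),

$$
d\Lambda\ge\sum_W\frac{2\,ds}{\omega\,u_W}.
$$

The inner points contribute at most $Cn\sum_Wu_W^{-1}$ to the drift of $\omega$. The Itô correction for the logarithm is negative. Therefore

$$
\log(\omega_s/\omega_0)\le\xi_s+Cn\Lambda_s+O_s,
$$

where $\xi$ is a continuous local martingale with $\langle\xi\rangle_s\le\beta\Lambda_s$.

Since $\omega_s\ge|I_s|$, the left side is at least $-\Lambda_s-1$. For $c_1$ small and $K$ large, the exceptional event thus forces $\xi_s\ge c_0K/2$ while $\langle\xi\rangle_s\le\beta c_1K$. The exponential martingale inequality gives the bound. ∎

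*Proof of Theorem 3(i).* Assume $\lambda_{n+K+1}\le h$, and put $z_j=g_s(\lambda_{n+1+j})$. Stop with *success* when $\Lambda_s=\Lambda_*$. Stop with *failure* if $z_K-g_s(0)$ has first increased by $h$.

Until then the driver stays in $[-2h,2h]$, and $\partial_s(z_K-g_s(0))\ge4/h$. So the run lasts at most $h^2$, and (10) and Lemmas 6 and 7 apply.

An outer eigenvalue $z$ contributes to $dO_s$ the amount

$$
-\frac{2\beta\,ds}{\omega(z-W_+)}=-\beta\,d\log\big(z-g_s(0)\big)\le0.
$$

Since $z_K-z_j$ decreases, failure means that $z_j-g_s(0)$ has at least doubled for every $j\le K$. The far points contribute at most $CL\int ds/\omega\le CLh$, because $2\,ds/\omega=-dg_s(0)$. Hence at failure

$$
O_s\le-\beta K\log2+CLh\le-c_0K.
$$

By Lemma 9, failure has probability at most $Ce^{-cK}$.

On success, the far points contribute to the logarithm of the density a function that oscillates by at most $CnLe^{-\Lambda_*}\le C\delta$. Delete them, at a total variation cost $C\delta$, and apply Lemma 8. Composing the flows gives the required map in $\mathcal S_0$. On failure, or if $\lambda_{n+K+1}>h$, take $f(x)=\lambda_{n+1}x$. ∎

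*Proof of Theorem 3(ii).* With two drivers, an outer point $z$ of charge $\gamma$ contributes to $dO_s$ the amount

$$
-\frac{2\gamma\,ds}{(z-W_+)(z-W_-)}. \tag{11}
$$

For an eigenvalue this is negative. If $z$ and both drivers lie in $[-H,H]$, it is at most $-\beta|dz|/(4H)$, by (4).

Assume that $K$ outer eigenvalues on each side start in $[-h,h]$. Declare failure when the $K$-th one on either side has moved by $h$. We can take $H=2h$, and the run lasts at most $h^2$.

Nearer eigenvalues on the same side move at least as much as the $K$-th. So at failure

$$
O_s\le-\beta K/8+CLh^2\le-c_0K.
$$

We conclude as in (i). ∎

### 5.3. Ratios of spacings

*Proof of Theorem 5.* Let $X$ have law $J_n(\beta-1)$, and put $\theta(x)=\log(x/(1-x))$. By (A2) and the mean value theorem, applying any $f\in\mathcal S$ to $X$ changes each coordinate of $R_i(X)$ by at most

$$
4\big(\theta(X_{i+r+1})-\theta(X_i)\big).
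$$

By Appendix B, for large $n$ there is an index $i=i(n)$ for which this quantity has expectation at most $C/n$. Let $\pi_n$ be the law of $R_i(X)$.

Suppose $\min(k,N-k)\ge n+2$. Apply Theorem 1(ii) to the block in which $\lambda_k$ occupies position $i$. This gives

$$
\Big|\mathbb E\Phi(R_k)-\int\Phi\,d\pi_n\Big|\le C/n.
$$

Apply this with two values of $n$ to a single large Gaussian ensemble. It follows that $(\pi_n)$ is a Cauchy sequence in the bounded Lipschitz metric, and that it converges at rate $C/n$ to a law $\pi_{\beta,r}$. This proves the first statement.

For the second, use Theorem 3(ii) instead, with $n=\lfloor cN/\log N\rfloor$ and $c$ small enough that the total variation error is $O(N^{-1})$. ∎

## 6. Large $N$ limit at the hard edge: the first correction

The smallest Jacobi point is of order $n^{-2}$, and on this scale $f$ is linear up to a relative error $O(n^{-2})$. To prove Theorem 4, it therefore remains to show that $f'(0)$ is concentrated. We do this by moving the wall.

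We treat two cases together.

- *The Wishart case.* Here $c_N=N+a/\beta$, the integer $n\le N-2$ is large, and $f$ is the map built in Section 4, with arbitrarily small error.
- *The case of Theorem 4.* Here $n=\lfloor cN/\log N\rfloor$, and $f$ is the map built in Section 5, with $\delta=O(N^{-3})$. We choose $h$ and $K\asymp N$ so that $\mathbb P(\lambda_{n+K+1}>h/2)$ is exponentially small.

### 6.1. The size of $c_N$

The equilibrium measure is stationary under smooth vector fields $\varphi$ that vanish at $0$ and $A$. This means that

$$
\int V_0'\varphi\,d\mu=\frac\beta2\iint\frac{\varphi(x)-\varphi(y)}{x-y}\,d\mu(x)\,d\mu(y).
$$

For $\varphi(x)=x(1-x/A)/(x+\eta)$, the double integral equals

$$
-\frac1A+\eta\Big(1+\frac\eta A\Big)\Big(\int\frac{d\mu(x)}{x+\eta}\Big)^2.
$$

Letting $\eta\to0$ gives $\int(1-x/A)V_0'\,d\mu=\frac\beta2(\pi^2\rho_0^2-1/A)$. Hence $c_N\sim\frac\beta2\pi^2\rho_0^2N^2$.

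### 6.2. Concentration of $f'(0)$

Define

$$
D=n(a+\beta)+\frac\beta2n(n-1)+\frac{a(\beta-1)}\beta,
$$

$$
\Xi(t)=e^{-a(V(t)-V(0))/\beta}\;\mathbb E\Big[\mathbf 1_{\lambda_1>t}\prod_{i=1}^N\Big(1-\frac t{\lambda_i}\Big)^a\Big].
$$

For $f\in\mathcal S_0$, put $\psi(f,t)=0$ if $t\ge f(1^-)$. Otherwise put

$$
\psi(f,t)=(1-z)^D\Big(\frac{f'(0)}{f'(z)}\Big)^{\Delta(a)},\qquad z=f^{-1}(t).
$$

Uniformly in $f$ and $t\ge0$, for large $n$,

$$
\psi(f,t)=e^{-Dt/f'(0)}+O(1/D). \tag{12}
$$

Indeed, for $z\le1/2$, (A1) shows that both $-\log\psi$ and $Dt/f'(0)$ equal $Dz+O(Dz^2+z)$ and exceed $cDz$. The difference in (12) is then at most $C(Dz^2+z)e^{-cDz}\le C/D$. In the remaining cases, (A1) shows that both terms are $O(e^{-cD})$.

Let $t$ be $1/c_N$ or $2/c_N$. We claim that

$$
\Xi(t)=\mathbb E\,\psi(f,t)+O(n^{-2}). \tag{13}
$$

Condition on $\lambda_{n+1},\dots,\lambda_N$. If $t\ge b_+=\lambda_{n+1}$, both sides have conditional value zero. Otherwise the conditional value of the left side is $Z(t)/Z(0)$, up to an arbitrarily small error caused by (9) and by the approximation of $V$.

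In the case of Theorem 4, suppose $\lambda_{n+K+1}\le h$, and apply (8) to the first run, with $E$ the event of success. The bound on failure also holds under $Q_t$, because it used only that the particles and the wall lie in $g_s([0,b_+])$. Deleting the far points multiplies the ratio of the $Z_\tau$'s by $1+O(\delta)$. In the Wishart case there is no first run.

Now apply (8) to the run of Lemma 8. At its end only the charges at $b_\pm$ matter, up to an arbitrarily small error. By scaling, $Z_\tau(y)$ is then proportional to $(b_+(\tau)-y)^D$. The chain rule and the boundedness of $\psi$ give

$$
Z(t)/Z(0)=\mathbb E[\psi(f,t)\mid\lambda_{n+1},\dots,\lambda_N]+O(n^{-2}).
$$

This proves (13), apart from the contribution to $\Xi(t)$ of the event $\lambda_{n+K+1}>h$. We bound that contribution while evaluating $\Xi$.

In the Wishart case, translating all eigenvalues by $t$ gives $\Xi(t)=e^{-c_Nt}$ exactly.

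In the case of Theorem 4, substitute $\lambda_i\to t+(1-t/A)\lambda_i$ in the integral defining $\Xi(t)$. Since $t=O(N^{-2})$, Taylor expansion gives

$$
\Xi(t)=\mathbb E\exp\big(-tc_N-tN(T-\mathbb ET)+O(N^{-2})\big).
$$

The integrand is bounded. After the substitution, the excluded event lies in $\{\lambda_{n+K+1}>h/2\}$, so its contribution is exponentially small. Moreover,

$$
\Xi(t)=e^{-tc_N}+O\big((1+\operatorname{Var}T)/N^2\big).
$$

Put $\epsilon=n^{-2}$ in the Wishart case, and $\epsilon=n^{-2}+N^{-2}\operatorname{Var}T$ otherwise. Let $S=D/(c_Nf'(0))$. Then (12) and (13) give $\mathbb Ee^{-jS}=e^{-j}+O(\epsilon)$ for $j=1,2$. Consequently

$$
\mathbb E\big(e^{-S}-e^{-1}\big)=O(\epsilon),\qquad \mathbb E\big(e^{-S}-e^{-1}\big)^2=O(\epsilon). \tag{14}
$$

### 6.3. The distribution function

Let $G_n(x)=\mathbb P(DX_1\ge x)$ for $X$ of law $J_n(a)$. By Appendix B, the first two derivatives of $G_n$ are bounded on compact subsets of $(0,\infty)$, uniformly in large $n$.

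By (14), the event $|S-1|>1/2$ has probability $O(\epsilon)$. On its complement, (A1) gives $Df^{-1}(x/c_N)=xS+O(1/D)$. The independence of $f$ and $X$ therefore yields

$$
F_N(x/c_N)=\mathbb E\,G_n(xS)+O(\epsilon).
$$

Expand $G_n(xS)$ to first order in $e^{-S}-e^{-1}$, with a quadratic remainder. Then (14) gives

$$
F_N(x/c_N)=G_n(x)+O(\epsilon). \tag{15}
$$

In the Wishart case, let $N\to\infty$ with $n$ fixed. This shows that $G_n(x)=F_\infty(x)+O(n^{-2})$. Inserting this in (15) proves (3). Taking $n=N-2$ in the Wishart case gives the error $O(N^{-2})$ stated after Theorem 4. ∎

## 7. Analytic potentials at the soft edge

At a soft edge there is no charge on the left from which to create a driver. We insert one, and cancel its effect near the edge by a polynomial.

*Proof of Theorem 3(iii).* Put $H=C_0h$. The constant $C_0$ is chosen large in Step 4, in terms of $\beta$ only. The constants of the theorem are chosen afterwards.

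Condition on $\lambda_{n+1},\dots,\lambda_N$, and let $q$ be the conditional probability that $\lambda_1<-\ell$. In view of the stated error, we may assume

$$
|\lambda_{n+1}|\le\ell,\qquad \lambda_{n+K+1}\le h,\qquad q<1/2.
$$

**Step 1: the force points towards the spectrum.** Let

$$
\mathcal F(x)=-V'(x)+\sum_{j\ge n+2}\frac\beta{x-\lambda_j}.
$$

On $[-H,\lambda_{n+1})$ we have $\mathcal F'\le CL-\beta K/(4H^2)\le-\beta K/(8H^2)$.

Suppose that $\mathcal F(-h/2)<0$. Then the density of $\lambda_1$, given all other eigenvalues, decreases on $[-h/2,\lambda_2)$. Since $\lambda_2\le\ell\le h/8$, this forces $q\ge3/5$, a contradiction.

Hence $\mathcal F\ge c_3K/h$ on $[-H,-h]$, where $c_3>0$ depends only on $\beta$ and $C_0$.

**Step 2: an artificial wall.** Restrict the particles to $y>-h$, and multiply the weight by $E_m(y/h)^{n+1}$, where $E_m$ is the Weierstrass factor

$$
E_m(z)=(1+z)\exp\Big(\sum_{j=1}^m\frac{(-z)^j}j\Big).
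$$

We have $E_m\le1$ on $(-1,0]$, and $|\log E_m(z)|\le2|z|^{m+1}$ for $|z|\le1/2$. So the conditional law changes by at most $C(q+n^2(\ell/h)^m)$ in total variation.

Split $(y+h)^{n+1}$ into a charge $n$ at $b_-=-h$ and a driver at $-h-\varepsilon$. Create $W_+$ by (9).

The polynomial in the exponent of $E_m(y/h)^{n+1}$ is bounded by $C_1^mn$ for $|y|\le16H$. As in Section 5.1, represent it by far points on the circle of radius $8H$. Their total absolute charge is a small multiple of $K$, because $C^mn\le K$ with $C$ large. Represent $V$ as before.

**Step 3: the flow.** Activate both drivers, and put $z_K=g_s(\lambda_{n+K+1})$. Stop with success when $\Lambda_s=\Lambda_*$. Stop with failure when $z_K$ has moved by $h$, or when $W_-=-H$. Since $\partial_sz_K\ge2/H$, the run lasts at most $C_0h^2/2$.

At a failure of the first kind, (11) shows that the outer eigenvalues contribute at most $-\beta K/(4C_0)$ to $O_s$. By (10), the far points contribute only a small multiple of $K$. So this failure has probability at most $Ce^{-cK}$, by Lemma 9.

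**Step 4: the left driver does not escape.** Let $\mathcal F_s(x)=\sum_{p\text{ outer}}\gamma_p/(x-p(s))$. We compare it with $\mathcal F$ on $[-H,-h]$.

- The outer eigenvalues move to the right, which increases the force.
- By (10), the force due to $V$ changes by $O(LH^2)$.
- The force due to the polynomial is a small multiple of $K/h$.

Therefore $\mathcal F_s\ge c_3K/(2h)$ on $[-H,-h]$ throughout the run.

Put $\phi(x)=\max(-h-x,0)^2$ and $\Psi=\sum_{p\text{ inner}}\gamma_p\phi(p)$. Since $\phi$ is nonincreasing and $n\beta\ge1$, the particles compensate the possibly negative charge at $b_+$. Hence $\Psi\ge n\phi(b_-)$.

A driver $W$ and an inner point $p$ that is not a driver contribute to the drift of $\Psi$ the amount

$$
2\gamma_p\,\frac{\phi'(W)-\phi'(p)}{W-p}\le4|\gamma_p|.
$$

The interaction of the two drivers and the Itô terms are bounded. The outer terms $2\phi'(W)\mathcal F_s(W)$ are nonpositive. So the drift of $\Psi$ is at most $C(\beta)n$.

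The martingale part of $\Psi$ has quadratic variation $O(H^4)$. It therefore stays below $nh^2$ except with probability $e^{-cn^2}$. Outside that event,

$$
\phi(b_-)\le\big(C(\beta)C_0+2\big)h^2,
$$

and so $b_-\ge-H/3$ if $C_0$ is large.

Whenever $W_-\le-H/2$, the inner points then contribute $O(n/H)$ to the drift of $W_-$. Its total drift is thus at least $cK/h$. To pass from $-H/2$ to $-H$ requires

$$
B_{W_-}(s)-B_{W_-}(s')\ge c\big(H+K(s'-s)/h\big)
$$

for some $s<s'\le H^2$. A union bound over time intervals of length $H^2/K^2$ shows that this has probability at most $CK^2e^{-cK}$.

**Step 5: conclusion.** On success, deleting the far points costs at most $Cn(L+K)e^{-\Lambda_*}$ in total variation. The remaining configuration has charge $n$ at $b_-$, so Lemma 8 makes its ensemble an image of $J_n(n)$, up to an arbitrarily small error. Compose the flows and average over the conditioned eigenvalues. ∎

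## 8. Conclusion

For Wishart matrices, the smallest eigenvalues at finite $N$ and their hard edge limit are independent random conformal images of the same Jacobi ensemble. The observation of [1], that corrections modify the scaling variable, thus holds exactly once the new variable is allowed to be random. Analogous representations hold in the bulk and at the soft edge, and they persist for analytic potentials beyond all orders in $1/N$. At a hard edge, we also controlled $f'(0)$ well enough to identify the first correction.

We have not determined the law of the scale of $f$ in the bulk, or of its shift and scale at a soft edge. This is why Theorem 5 concerns ratios of spacings. It is natural to expect that the terms $s^2F'$ and $F''$ of [5] come from the mean curvature of $f$ and the variance of its shift. Computing these moments from the flow for a general potential remains open.

## Appendix A. Some facts about univalent maps

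A function $f\in\mathcal S_0$ is univalent in the unit disc. Koebe's growth and distortion theorems [20, Ch. 3] give, for $0\le x<1$,

$$
\frac x{(1+x)^2}\le\frac{f(x)}{f'(0)}\le\frac x{(1-x)^2},\qquad
\frac{1-x}{(1+x)^3}\le\frac{f'(x)}{f'(0)}\le\frac{1+x}{(1-x)^3}. \tag{A1}
$$

For $f\in\mathcal S$ and $0<x<1$, apply Bieberbach's bound on the second coefficient in the disc of radius $\min(x,1-x)$ about $x$. This gives

$$
\Big|\frac{f''(x)}{f'(x)}\Big|\le\frac4{\min(x,1-x)}\le4\theta'(x),\qquad\theta(x)=\log\frac x{1-x}. \tag{A2}
$$

**Lemma A.** *Let $\Omega$ be one of the three slit planes used above. Let $f_j$ be random univalent functions on $\Omega$, real and increasing on $\Omega\cap\mathbb R$, and independent of random vectors $X^{(j)}$ in $(\Omega\cap\mathbb R)^n$. Suppose that $X^{(j)}\to X$ in law in this space, and that $f_j(X^{(j)})\to\lambda$ in law. If $X$ and $\lambda$ each have distinct coordinates almost surely, then $\lambda$ has the law of $f(X)$ for a function $f$ of the same kind, independent of $X$. The condition $f_j(0)=0$, if imposed, passes to $f$.*

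*Proof.* By Koebe's theorems, bounds on a univalent function at two distinct points give bounds on every compact subset of $\Omega$. These bounds are uniform over compact sets of such pairs of points. Since $n\ge2$, the $f_j$ are tight for locally uniform convergence.

Along a subsequence, $(f_j,X^{(j)})$ converges in law to an independent pair $(f,X)$, and $f(X)$ has the law of $\lambda$. By Hurwitz's theorem, $f$ is univalent or constant. It cannot be constant, because $\lambda$ has distinct coordinates. ∎

## Appendix B. Two estimates for the Jacobi ensemble

**A small spacing.** Let $X$ have law $J_n(\beta-1)$. Differentiating Selberg's integral [18, §2.5] in the exponent at $0$ gives

$$
-\mathbb E\sum_i\log X_i=\sum_{j=0}^{n-1}\Big[\frac{\Gamma'}\Gamma\Big(2\beta+\frac{(n+j-1)\beta}2\Big)-\frac{\Gamma'}\Gamma\Big(\beta+\frac{j\beta}2\Big)\Big]\le Cn.
$$

By symmetry, $\mathbb E\sum_i|\theta(X_i)|\le Cn$. Since the points are ordered,

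$$
\mathbb E\big[\theta(X_{\lfloor2n/3\rfloor})-\theta(X_{\lceil n/3\rceil})\big]\le C.
$$

Sum the increments $\theta(X_{i+r+1})-\theta(X_i)$ over this range of indices. For large $n$, one of them has expectation at most $C(\beta,r)/n$.

**Regularity of the smallest point.** Let $X$ have law $J_n(a)$ with $a>-\beta$, and let $p$ be the density of $X_1$. Differentiating under the integral gives

$$
\frac{p'(x)}{p(x)}=\frac ax-\frac{\beta-1}{1-x}-\beta\,\mathbb E\Big[\sum_{i\ge2}\frac1{X_i-x}\,\Big|\,X_1=x\Big].
$$

Integration by parts along the vector field $\sum_{i\ge2}(1-X_i)\partial_i$ gives

$$
\mathbb E\Big[\sum_{i\ge2}(1-X_i)\Big(\frac\beta{X_i-x}+\frac a{X_i}\Big)\,\Big|\,X_1=x\Big]=\frac\beta2n(n-1).
$$

Each summand is at least $(\beta+\min(a,0))(1-X_i)/(X_i-x)$. Hence $|p'/p|\le C(x^{-1}+n^2)$ for $x\le1/2$.

Since $D\asymp n^2$, the density of $DX_1$ has a logarithmic derivative that is bounded on compact subsets of $(0,\infty)$, uniformly in large $n$. Its integral is one, so the density and its derivative are bounded there too.

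## References

1. A. Perret and G. Schehr, Finite $N$ corrections to the limiting distribution of the smallest eigenvalue of Wishart complex matrices, *Random Matrices Theory Appl.* 5 (2016); arXiv:1506.02387.
2. A. Edelman, A. Guionnet and S. Péché, Beyond universality in random matrix theory, *Ann. Appl. Probab.* 26 (2016).
3. F. Bornemann, A note on the expansion of the smallest eigenvalue distribution of the LUE at the hard edge, *Ann. Appl. Probab.* 26 (2016); W. Hachem, A. Hardy and J. Najim, Large complex correlated Wishart matrices: the Pearcey kernel and expansion at the hard edge, *Electron. J. Probab.* 21 (2016).
4. P. J. Forrester and A. K. Trinh, Finite size corrections at the hard edge for the Laguerre $\beta$ ensemble, arXiv:1903.08823.
5. F. Bornemann, Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge, arXiv:2403.07628; Part III, arXiv:2506.18673.
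6. J. Liu, Q. Mao and L. Zhang, Edgeworth expansions of extreme eigenvalue distributions for random unitary ensembles, arXiv:2609.39169.
7. P. J. Forrester, A. A. Rahman and B.-J. Shen, The random matrix hard edge: applications, exact PDFs and large $N$ expansions, arXiv:2611.10990.
8. J. Ramírez and B. Rider, Diffusion at the random matrix hard edge, *Comm. Math. Phys.* 288 (2009).
9. J. Ramírez, B. Rider and B. Virág, Beta ensembles, stochastic Airy spectrum, and a diffusion, *J. Amer. Math. Soc.* 24 (2011).
10. P. Bourgade, L. Erdős and H.-T. Yau, Universality of general $\beta$-ensembles, *Duke Math. J.* 163 (2014).
11. P. Bourgade, L. Erdős and H.-T. Yau, Edge universality of beta ensembles, *Comm. Math. Phys.* 332 (2014).
12. M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, *J. Math. Phys.* 55 (2014).
13. F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality, *Comm. Math. Phys.* 338 (2015).
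14. B. Rider and P. Waters, Universality of the stochastic Bessel operator, *Probab. Theory Related Fields* 175 (2019).
15. O. Schramm and D. B. Wilson, SLE coordinate changes, *New York J. Math.* 11 (2005).
16. J. Dubédat, Euler integrals for commuting SLEs, *J. Stat. Phys.* 123 (2006).
17. J. Miller and S. Sheffield, Imaginary geometry I: interacting SLEs, *Probab. Theory Related Fields* 164 (2016); S. Sheffield, Conformal weldings of random surfaces: SLE and the quantum gravity zipper, *Ann. Probab.* 44 (2016).
18. G. W. Anderson, A. Guionnet and O. Zeitouni, *An Introduction to Random Matrices*, Cambridge University Press, 2010.
19. G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, *Comm. Math. Phys.* 317 (2013).
20. G. F. Lawler, *Conformally Invariant Processes in the Plane*, American Mathematical Society, 2005.
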